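\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,cite}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\Vol{\mathop{\rm Vol}\nolimits}
\def\Ric{\mathop{\rm Ric}\nolimits}
\def\Ker{\mathop{\rm Ker}\nolimits}
\def\Mas{\mathop{\rm Mas}\nolimits}
\def\ind{\mathop{\rm ind}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\CP{\mathbb{CP}}
\def\RP{\mathbb{RP}}
\def\cA{{\cal A}}
\def\cP{{\cal P}}
\def\d{{\rm d}}
\def\pd{\partial}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\epsilon}
\def\ze{\zeta}
\def\la{\lambda}
\def\om{\omega}
\def\si{\sigma}
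\def\vp{\varphi}
\def\De{\Delta}
\def\Th{\Theta}
\def\na{\nabla}
\def\iy{\infty}
\def\ra{\rightarrow}
\begin{document}
\title{Lagrangian mean curvature flow past singularities, and lower
bounds for volume in Hamiltonian isotopy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L$ be a compact Lagrangian in a compact K\"ahler--Einstein
manifold of any dimension. We define a level set version $L_t$,
$t\ge 0$, of Lagrangian mean curvature flow, which agrees with the
classical flow while that is smooth and embedded. Our main result is
that if $L$ is heavy in the sense of Entov and Polterovich, for
instance if it has nonzero Floer cohomology, then so is every $L_t$.
Thus, whatever singularities occur, the flow never vanishes and never
becomes displaceable. It accumulates on a heavy set which is minimal
Lagrangian in the viscosity sense.

The same mechanism bounds volume from below. Every Hamiltonian
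deformation of the product of $n$ unit circles in $\C^n$ has
$\Vol^{1/n}\ge\sqrt{2\pi e}$, where Oh's conjecture predicts $2\pi$.
In $\CP^n$, the real projective space is the unique heavy Lagrangian
of least volume. By a separate argument, the product of equators in
$(S^2)^n$ minimizes volume in its Hamiltonian isotopy class for
all~$n$.
\end{abstract}

\section{Introduction}
\label{s1}

Let $(M,J,g)$ be a K\"ahler manifold of complex dimension $n$, with
K\"ahler form $\om$ and $\Ric=\la g$. For a function $v$ and an
$n$-plane $\Pi\subset T_xM$, write $\De_\Pi v$ for the trace of the
Hessian $\na^2v$ on $\Pi$. We shall work with three notions.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item A {\it barrier\/} is a smooth $v:M\times[0,\iy)\ra\R$ with
$\pd_tv\ge\De_\Pi v$ for all Lagrangian planes $\Pi$. We write
$v_t=v(\,\cdot\,,t)$.
\item The {\it Lagrangian level set flow\/} of a compact set
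$K\subset M$ is the family
\begin{equation}
K_t=\bigl\{x\in M:v_t(x)\ge 0\text{ for all barriers $v$ with
$v_0\vert_K\ge 0$}\bigr\}.
\label{eq1}
\end{equation}
\item A compact set $K$ in a compact $M$ is {\it heavy\/} \cite{EnPo}
if $\ze(F)\ge\min_KF$ for all smooth $F$, where $\ze$ is the
homogenized spectral invariant of Hamiltonian Floer theory. Heavy
sets cannot be displaced by Hamiltonian isotopies, and Lagrangians
with nonzero Floer cohomology are heavy.
\end{itemize}
See \S\ref{s2} and \S\ref{s3} for details.

Joyce, Lee and Schoen \cite{JLS} regard the critical points of volume
in a Hamiltonian isotopy class as its best representatives. They
construct small ones, and ask in \cite[\S 7]{JLS} for a theory of the
gradient flow of volume on the whole class. For graded Lagrangians in
Calabi--Yau manifolds, and monotone Lagrangians when $\la>0$, mean
curvature flow is such a gradient flow. It is the basis of the
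programme of Thomas and Yau \cite{ThYa} and Joyce \cite{Joyc}. But it
develops singularities; in Calabi--Yau surfaces it does so in every
Hamiltonian isotopy class \cite{Neve}. The basic problem is to
continue the flow without losing the Floer theory of the Lagrangian.
We do this at the level of sets.
\medskip

\noindent{\bf Theorem A.} {\it Let\/ $L$ be a compact Lagrangian in a
compact K\"ahler--Einstein manifold\/ $M,$ and\/ $L_t,$ $t\ge 0,$ its
Lagrangian level set flow.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[{\rm(i)}] We have $(L_s)_t=L_{s+t},$ and\/ $L_t$ equals the
classical mean curvature flow for as long as that is smooth and
embedded. Near any point with\/ $t>0$ where the $L_t$ form a smooth
family of\/ $n$-submanifolds, they are Lagrangian and move by mean
curvature.
\item[{\rm(ii)}] If\/ $L$ is heavy, then $L_t$ is heavy for all\/
$t\ge 0$. In particular it is nonempty and non-displaceable.
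\item[{\rm(iii)}] If\/ $L$ is heavy, so is
$L_\iy=\bigcap_T\overline{\bigcup_{t\ge T}L_t}$. It is weakly minimal
Lagrangian: if\/ $\phi$ is smooth and\/ $\phi\vert_{L_\iy}$ has a local
minimum at\/ $x,$ then $\De_\Pi\phi\ge 0$ for some Lagrangian plane
$\Pi\subset T_xM$.
\end{itemize}}

No symmetry, smallness or hypothesis on the singularities is needed,
and $L$ may be null-homologous. We do not prove that $L_t$ has finite
$n$-dimensional measure after a singularity; see \S\ref{s7}.

Other Lagrangian continuations past singularities that we know of need
a particular singularity, as in Begley and Moore \cite{BeMo}, or a
symmetry reducing the problem to curves, as in Evans \cite{Evan}; see
also \cite{FKW}. Level set flow for hypersurfaces is due to
Evans--Spruck \cite{EvSp} and Chen--Giga--Goto \cite{CGG}, and in
higher codimension to Ambrosio and Soner \cite{AmSo}; see also
\cite{Ilma,SoTo}. Definition \eqref{eq1} adapts these by allowing only
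Lagrangian planes, as Harvey and Lawson \cite{HaLa} do in the elliptic
setting, and (i) is proved by the usual methods. The main new point is
(ii). It rests on the fact that $\De_\Pi F$ has two meanings. It is the
operator of the flow, and it is minus the rate at which the Hamiltonian
flow of $F$ turns the Lagrangian angle of $\Pi$. Along an orbit
carrying a spectral invariant, the grading of Floer homology bounds the
total turning.

A flow which survives for a long time must start with large volume.
This bears on Oh's conjecture \cite{Oh2} that the tori
\begin{equation*}
T^n_{a_1,\ldots,a_n}=\bigl\{z\in\C^n:\vert z_j\vert=a_j,\
j=1,\ldots,n\bigr\}
\end{equation*}
minimize volume in their Hamiltonian isotopy classes.
\medskip

\noindent{\bf Theorem B.} {\it Let\/ $L\subset\C^n$ be Hamiltonian
isotopic to $T^n_{a_1,\ldots,a_n},$ with\/ $a=\min_ja_j,$ or let\/ $L$
be a monotone Lagrangian torus, with\/
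$\int_D\om=\frac12\pi a^2\Mas(D)$ for all discs $D$ with boundary in
$L$. Then $L_t\ne\emptyset$ for all\/ $t\le\frac12a^2,$ and}
\begin{equation}
\Vol(L)^{1/n}\ge\sqrt{2\pi e}\;a.
\label{eq2}
\end{equation}

The time $\frac12a^2$ is sharp, as $T^n_{a,\ldots,a}$ shows. For that
torus, Oh's conjecture is \eqref{eq2} with $2\pi=6.28\ldots$ in place
of $\sqrt{2\pi e}=4.13\ldots$. For unequal radii and $n\ge 3$ the
conjecture usually fails \cite{Vit3,IrOn}. Indeed, if the numbers
$a_j^2-a^2$ generate a dense subgroup of $\R$, then by Chekanov's
classification \cite{Chek} the class contains product tori with all
radii arbitrarily close to $a$. So for equal radii, and for generic
radii when $n\ge 3$, Theorem B determines the infimum of $\Vol^{1/n}$
to within a factor $1.53$, independently of~$n$.

The general lower bound known before is Viterbo's isoperimetric
inequality \cite{Vit3}; see \cite{ELS,LeYe} for partial results when
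$n=2$. Viterbo's inequality applies to all compact Lagrangians. These
include $\{e^{is}x:s\in\R,\ x\in S^{n-1}\}$, which has
$\Vol^{1/n}\sim\sqrt{2\pi e/n}$ and bounds no disc with area in
$(0,\frac\pi2)$. So an inequality of that kind can give at best
$\Vol^{1/n}\ge Ca/\sqrt n$.

We also prove two sharp results.
\medskip

\noindent{\bf Theorem C.} {\it Every heavy Lagrangian $L$ in $\CP^n$
has $\Vol(L)\ge\Vol(\RP^n),$ with equality only if\/ $L$ is congruent
to $\RP^n$.}
\medskip

\noindent{\bf Theorem D.} {\it For every $n,$ the product of the
equators in a product of\/ $n$ unit\/ $2$-spheres minimizes volume in
its Hamiltonian isotopy class.}
\medskip

As $\RP^n$ is heavy over $\Z_2$, Theorem C extends the theorem of
Kleiner and Oh \cite{Oh1} from one Hamiltonian isotopy class to all
Lagrangians with nonzero Floer cohomology. Integral geometry gives the
lower bound $(b/(n+1))^{1/2}\Vol(\RP^n)$ when the Floer cohomology has
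rank $b$ \cite{Gold,DREv}. This is better for large $b$, but does not
imply Theorem C. Theorem D was proved for $n=2$ by Iriyeh, Ono and
Sakai \cite{IOS}. Our proof follows their outline, with a new
determinant inequality, and does not use the flow.

Section \ref{s2} collects the symplectic background, and \S\ref{s3}
develops the level set flow. We prove Theorem A in \S\ref{s4}, Theorem
B in \S\ref{s5}, and Theorems C and D in \S\ref{s6}. Section \ref{s7}
discusses what is left open.

\section{Background material}
\label{s2}

\subsection{Hamiltonian flows and Lagrangian planes}
\label{s21}

We take $\om(v,w)=g(Jv,w)$. Lagrangian submanifolds are compact and
embedded, without boundary. If a submanifold $L$ has mean curvature
vector $H$ and Laplacian $\De_L={\rm div}\,\na$, then
\begin{equation}
\De_L(F\vert_L)=\De_{TL}F+g(H,\na F).
\label{eq3}
\end{equation}

A Hamiltonian $F_s$, $s\in\R/\Z$, has vector field $X_F=-J\na F$, so
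that $X_F\cdot\om=\d F$, and flow $\vp^s$. A {\it capped orbit\/}
$(\ga,D)$ is a 1-periodic orbit with a disc bounding it. Its
{\it action\/} is
\begin{equation*}
\cA_F(\ga,D)=\int_0^1F_s(\ga(s))\,\d s+\int_D\om.
\end{equation*}
Choose a Lagrangian plane $\Pi_0$ at $\ga(0)$ and put
$\Pi_s=\d\vp^s(\Pi_0)$. Trivialize $TM$ unitarily over $D$. The
Lagrangian angle $\theta(s)$ of $\Pi_s$ is the argument of the complex
determinant of a basis of $\Pi_s$, chosen continuously in $s$. We call
$\Th=\theta(1)-\theta(0)$ the {\it turning\/} of $\Pi_0$
along~$(\ga,D)$.

\begin{lem} If\/ $\Ric=\la g$ then
$\Th=\la\int_D\om-\int_0^1\De_{\Pi_s}F_s\,\d s$.
\label{lem21}
\end{lem}

\begin{proof} Let $\xi_1,\ldots,\xi_n$ be a basis of $\Pi_s$ carried by
the flow, so that $\na_s\xi_j=-J\na^2F(\xi_j)$. An orthonormal basis
$e_j$ of $\Pi_s$ is a unitary basis of $TM$. So the section
$\Xi=\xi_1\wedge\cdots\wedge\xi_n$ of $\Lambda^n_\C TM$ satisfies
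$\na_s\Xi=\kappa\,\Xi$, where
${\rm Im}\,\kappa=\sum_jg(-J\na^2F(e_j),Je_j)=-\De_{\Pi_s}F$. In our
trivialization the connection on $\Lambda^n_\C TM$ is $\d+i\al$, where
$-\d\al$ is the Ricci form $\la\om$. Hence
$\dot\theta+\al(\dot\ga)=-\De_{\Pi_s}F$. Integrate and use Stokes'
Theorem.
\end{proof}

We normalize the Conley--Zehnder index $\mu$ to be $n$ at a
nondegenerate maximum of a $C^2$-small autonomous $F$. For
nondegenerate capped orbits and all $\Pi_0$,
\begin{equation}
\vert\Th-\pi\mu(\ga,D)\vert\le C_n,
\label{eq4}
\end{equation}
with $C_n$ depending only on $n$. This is because $\Th/\pi$ is within
$n$ of the Maslov index of the path $\Pi_s$ relative to $\Pi_0$, which
differs from $\mu$ by a H\"ormander index~\cite{RoSa}.

\subsection{Spectral invariants and heavy sets}
\label{s22}

Let $M$ be compact. Fix a coefficient field, of characteristic zero if
$\la<0$. Let $c(F)$ be the spectral invariant of the fundamental class
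of $M$. We use the following facts \cite{Oh4,Ushe,EnPo}.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[(S1)] $c(0)=0$ and $\min(F-G)\le c(F)-c(G)\le\max(F-G)$.
\item[(S2)] If $F$ is nondegenerate, then $c(F)=\cA_F(\ga,D)$ for a
capped orbit with $\mu(\ga,D)=n$.
\item[(S3)] For autonomous $F$, the limit
$\ze(F)=\lim_{k\ra\iy}c(kF)/k$ exists.
\end{itemize}
By (S1) the limit may be taken over real $k$, and $\ze$ also satisfies
(S1).

Heaviness is preserved by Hamiltonian isotopies, and heavy sets are
non-displaceable \cite{EnPo}. A Lagrangian whose Floer cohomology is
defined and nonzero is heavy. See \cite{EnPo,LeZa} for the monotone
case and \cite{FOOO} in general.

\section{The Lagrangian level set flow}
\label{s3}

In this section $M$ is a compact K\"ahler manifold or $\C^n$. Put
$\cP v=\pd_tv-\max_\Pi\De_\Pi v$, with the maximum over Lagrangian
planes. Thus barriers are the solutions of $\cP v\ge 0$.

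\subsection{Barriers and weak flows}
\label{s31}

If $\cP v^i\ge 0$ for $i=1,\ldots,m$, and $\Psi$ is smooth, concave and
nondecreasing in each variable, the chain rule gives
$\cP\Psi(v^1,\ldots,v^m)\ge 0$. One such $\Psi$ is the convolution
$\min_\de$ of $\min:\R^m\ra\R$ with an even mollifier supported in
$[-\de,\de]^m$. It satisfies $\min-\de\le\min_\de\le\min$, and
$\min_\de(a,b)=a$ when $a\le b-2\de$. Integrals of barriers against
positive measures are barriers too. In $\C^n$, both
$\pm(\vert z\vert^2+2nt)$ are barriers.

\begin{dfn} A {\it weak flow\/} is a set $Z\subset M\times[0,\iy)$,
with $Z\cap\{t\le T\}$ compact for all $T$, having the following
property. If $\phi$ is smooth and its restriction to
$Z\cap\{t\le t_0\}$ has a local minimum at $(x_0,t_0)$, where $t_0>0$,
then $\cP\phi(x_0,t_0)\le 0$. We write $Z_t$ for the slice at time~$t$.
\label{def31}
\end{dfn}

By \eqref{eq3}, along a mean curvature flow we have
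$(\frac{\d}{\d t}-\De_L)\phi=\pd_t\phi-\De_{TL}\phi$. So the track of a
smooth Lagrangian mean curvature flow on $[0,T]$ is a weak flow.

\begin{lem} If\/ $Z$ is a weak flow and\/ $\cP v\ge 0$ near
$Z\cap\{t_1\le t\le t_2\},$ then
$\min_{Z_{t_2}}v_{t_2}\ge\min_{Z_{t_1}}v_{t_1},$ where
$\min\emptyset=+\iy$.
\label{lem32}
\end{lem}

\begin{proof} For $\ep>0$ we have $\cP(v+\ep t)>0$. So $v+\ep t$ can
attain its minimum on this compact set only at time $t_1$. Let
$\ep\ra 0$.
\end{proof}

For compact $K$, let $Z(K)=\{(x,t):x\in K_t\}$. It is closed, by
\eqref{eq1}. In $\C^n$ it is also bounded, as one sees from the barrier
$R^2-\vert z\vert^2-2nt$ for large $R$. If $f$ has compact support then
$f+Ct$ is a barrier for large $C$, and it follows that $K_0=K$.

\begin{lem} Let\/ $Y\subset M\times[0,T]$ be closed and disjoint from
$Z(K),$ and let\/ $C>0$. Then there is a barrier $v\le 0$ with\/ $v=0$
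near $K\times\{0\}$ and\/ $v\le-C$ on~$Y$.
\label{lem33}
\end{lem}

\begin{proof} For each point of $Y$, take a barrier which is negative
there and nonnegative on $K\times\{0\}$. After adding a small constant
and rescaling, it is at least $2$ on $K\times\{0\}$ and less than $-1$
near the point. In $\C^n$, the barrier $R^2-\vert z\vert^2-2nt$ does
this for all points outside a compact set. So there are finitely many
such $v^i$ with $\min_iv^i<-1$ on $Y$. Put
$v=\psi(\min_1(v^1,\ldots,v^m))$, where $\psi$ is smooth, concave and
nondecreasing, with $\psi=0$ on $[0,\iy)$ and $\psi(-1)\le-C$.
\end{proof}

\begin{prop} $Z(K)$ is the largest weak flow with initial slice $K,$
and\/ $(K_s)_t=K_{s+t}$.
\label{prop34}
\end{prop}

\begin{proof} By Lemma \ref{lem32}, $Z=Z(K)$ contains every weak flow
starting at $K$. Suppose $Z$ is not a weak flow. Then some test
function has $\phi(x_0,t_0)=0$ and $\cP\phi(x_0,t_0)>0$. Adding
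$\dist(x,x_0)^4+(t-t_0)^2$ makes its minimum strict. Choose a small
closed ball $B$ about $x_0$, a small $r\in(0,t_0)$, and then a much
smaller $r'>0$. We can arrange that $\cP\phi>0$ on
$W=B\times[t_0-r,t_0+r']$, and that $\phi>0$ at the points of $Z$ on
the bottom and sides of $W$. Add to $\phi$ a nondecreasing function of
$t$, zero for $t\le t_0$ and large at $t_0+r'$, and subtract a small
constant. Then for some $\de>0$,
\begin{equation*}
\cP\phi>0\text{ on }W,\qquad \phi(x_0,t_0)<0,\qquad
\phi>3\de\text{ on }Z\cap\pd W.
\end{equation*}
Lemma \ref{lem33} with $Y=\pd W\cap\{\phi\le 3\de\}$ gives a barrier
$v$, zero on $K\times\{0\}$, with $v<\phi-2\de$ on $\pd W$. The
function equal to $\min_\de(v,\phi)$ on $W$ and to $v$ elsewhere is a
smooth barrier. It is zero on $K\times\{0\}$ and negative at
$(x_0,t_0)\in Z$, a contradiction.

The last claim follows from maximality, as weak flows can be
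restricted to $t\ge s$ and can be concatenated.
\end{proof}

\subsection{Smooth flows and long time limits}
\label{s32}

\begin{prop} {\rm(a)} If\/ $N^t,$ $t\in[0,T],$ is a smooth mean
curvature flow of embedded Lagrangians, then $(N^0)_t=N^t$.

{\rm(b)} Suppose that near a point with\/ $t>0,$ a weak flow is the
track of a smooth family of\/ $n$-submanifolds $N^t$. Then these are
Lagrangian and move by mean curvature.
\label{prop35}
\end{prop}

\begin{proof} As in \cite{AmSo}, we use $\eta=\frac12\dist(x,N^t)^2$,
which is smooth near the track.

(a) Let $Z=Z(N^0)$, which contains the track. Let $\nu$ be a small
normal vector at $p\in N^t$, and $A$ the second fundamental form. In a
parallel frame, the Hessian of $\eta$ at $\exp_p\nu$ is $-g(A,\nu)$ on
$T_pN^t$ and the identity on the normal space, up to
$O(\vert\nu\vert^2)$. So the sum of its $n$ smallest eigenvalues is
$-g(H,\nu)+O(\eta)$, while $\pd_t\eta=-g(H,\nu)$. Hence
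$\pd_t\eta-\De_\Pi\eta\le C\eta$ for all $\Pi$, and
$\cP(-e^{-Ct}\eta)\ge 0$ on some neighbourhood $\{\eta<2\de\}$.

Let $\tilde\eta$ be a smooth nondecreasing function of $\eta$, equal to
$\eta$ for $\eta\le\de$ and constant for $\eta\ge\frac32\de$. Then
$\cP(C't-\tilde\eta)\ge 0$ on $M\times[0,T]$ for some $C'>0$. Suppose
$Z_s=N^s$. By Lemma \ref{lem32}, $Z_t\subset\{\eta<\de\}$ for
$s\le t\le s+\de/(2C')$. Applying the lemma again, to $-e^{-Ct}\eta$,
gives $Z_t=N^t$ for these $t$. Finitely many such steps reach~$T$.

(b) Fix a point of the track, with tangent plane $V$. There
$\pd_t\eta=0$ and $\De_\Pi\eta\ge 0$, with equality only for $\Pi=V$.
Let $\psi$ vanish on the track. Testing with $\psi-j\eta$ gives
Lagrangian planes $\Pi_j$ with
$\pd_t\psi\le\De_{\Pi_j}\psi-j\De_{\Pi_j}\eta$. So $\Pi_j\ra V$ as
$j\ra\iy$. Hence $V$ is Lagrangian and $\pd_t\psi\le\De_V\psi$.
Replacing $\psi$ by $-\psi$ and using \eqref{eq3} gives
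$\pd_t\psi+g(H,\na\psi)=0$. Thus the normal velocity is~$H$.
\end{proof}

\begin{rem} Let $K$ be a compact $n$-submanifold with no Lagrangian
tangent plane. Then $\eta=\frac12\dist(\,\cdot\,,K)^2$ has
$\De_\Pi\eta\ge\ep>0$ near $K$ for all Lagrangian $\Pi$. The proof of
(a), with $-\eta-\ep t$, shows that $K_t=\emptyset$ for all $t>0$. So a
nonzero homology class does not keep this flow alive.
\end{rem}

\begin{prop} If\/ $M$ is compact, then
$K_\iy=\bigcap_T\overline{\bigcup_{t\ge T}K_t}$ is weakly minimal
Lagrangian, in the sense of Theorem {\rm A(iii)}.
\label{prop37}
\end{prop}

\begin{proof} Suppose not, and make the offending minimum strict as
before. After subtracting a constant, we get a closed ball $B$ about
some $x\in K_\iy$ and a function $\phi$ with $\phi(x)<0$, $\phi>0$ on
$K_\iy\cap\pd B$, and $\De_\Pi\phi<0$ on $B$ for all Lagrangian $\Pi$.
Choose $T$ so that $\phi>0$ on $K_t\cap\pd B$ for $t\ge T$. For small
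$\ep>0$ we have $\cP(e^{\ep t}\phi)>0$ on $B\times[0,\iy)$. So a
negative minimum of $e^{\ep t}\phi$ on $Z(K)\cap(B\times[T,T'])$ can
occur only at time $T$. Hence $\phi\ge-Ce^{-\ep t}$ on $K_t\cap B$ for
$t\ge T$, contradicting $\phi(x)<0$.
\end{proof}

\section{Completing the proof of Theorem A}
\label{s4}

The link with Floer theory is the following maximum principle. The
bound on the index of orbits carrying a spectral invariant is much used
in Hamiltonian dynamics \cite{GiGu}, and relations between turning,
curvature and quasimorphisms appear in~\cite{Shel}.

\begin{thm} Let\/ $v$ be a barrier on a compact K\"ahler--Einstein
manifold. Then $\ze(v_T)\ge\ze(v_0)$ for all\/ $T>0$.
\label{thm41}
\end{thm}

\begin{proof} Fix $k>0$, and consider the Hamiltonians
\begin{equation*}
F^t_s=ke^{\la t}v_t+G_s,\qquad t\in[0,T],\quad s\in\R/\Z.
\end{equation*}
We claim there are arbitrarily $C^2$-small $G$ for which $F^t$ is
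nondegenerate for almost all $t$. Perturbations of the Hamiltonian can
move $\vp^1(x)$ in any direction. By compactness there are
$G^1,\ldots,G^m$ such that, for $G=\sum\ep_iG^i$, the map
$\ep\mapsto\vp^1_{F^t}(x)$ is a submersion for all small $\ep\in\R^m$
and all $(x,t)$. By Sard's Theorem, for each $t$ almost every small
$\ep$ makes $F^t$ nondegenerate. The claim follows from Fubini's
Theorem. We take $G$ so small that $\vert G\vert\le 1$ and
\begin{equation}
\pd_tF^t\ge\la F^t+\De_\Pi F^t-1\quad\text{for all Lagrangian $\Pi$.}
\label{eq5}
\end{equation}

By (S1), $c(t)=c(F^t)$ is Lipschitz. Near a nondegenerate value of $t$
there are finitely many 1-periodic orbits, all nondegenerate and
varying smoothly. Their cappings of index $n$ give countably many
smooth action functions $a_i(t)$, with
$a_i'(t)=\int_0^1\pd_tF^t(\ga_i)\,\d s$. By (S2), $c(t)$ always equals
one of these. At almost every point of $\{c=a_i\}$ we have $c'=a_i'$.
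So for almost all $t$ there is a capped orbit $(\ga,D)$ of $F^t$ with
\begin{equation*}
\mu(\ga,D)=n,\qquad c(t)=\cA_{F^t}(\ga,D),\qquad
c'(t)=\int_0^1\pd_tF^t(\ga)\,\d s.
\end{equation*}
Carry any Lagrangian plane along $\ga$. Then \eqref{eq5}, Lemma
\ref{lem21} and \eqref{eq4} give
\begin{equation*}
c'(t)\ge\la\int_0^1F^t_s(\ga)\,\d s+\la\int_D\om-\Th-1
\ge\la c(t)-(\pi n+C_n+1).
\end{equation*}
Integrating, and removing $G$ by (S1), we obtain
\begin{equation*}
e^{-\la T}c(ke^{\la T}v_T)\ge c(kv_0)-C,
\end{equation*}
where $C$ depends only on $n,\la,T$. Divide by $k$ and let $k\ra\iy$.
\end{proof}

We can now prove Theorem A. The classical flow of $L$ stays Lagrangian,
by Smoczyk \cite{Smoc}, so (i) follows from Propositions \ref{prop34}
and~\ref{prop35}.

For (ii), let $F$ be smooth and $b<\min_{L_t}F$, with $b$ arbitrary if
$L_t$ is empty. Apply Lemma \ref{lem33} to $Y=\{F\le b\}\times\{t\}$
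with $C$ large. This gives a barrier with $v_0=0$ on $L$ and
$F\ge b+v_t$ on $M$. By Theorem \ref{thm41} and heaviness of $L$,
\begin{equation*}
\ze(F)\ge b+\ze(v_t)\ge b+\ze(v_0)\ge b.
\end{equation*}
So $L_t$ is nonempty and heavy.

For (iii), every neighbourhood of $L_\iy$ contains $L_t$ for large $t$.
Hence $L_\iy$ is heavy, and Proposition \ref{prop37} completes the
proof. The proofs of (ii) and (iii) apply to any compact heavy set in
place of~$L$.

\section{Lagrangian tori in $\C^n$}
\label{s5}

\subsection{Volume and extinction time}
\label{s51}

\begin{prop} If\/ $L$ is a compact Lagrangian in $\C^n$ and\/
$L_T\ne\emptyset,$ then $\Vol(L)\ge(4\pi eT)^{n/2}$.
\label{prop51}
\end{prop}

\begin{proof} We may suppose that $T>0$ and $0\in L_T$. Huisken's
kernel \cite{Huis},
$\rho(z,t)=(4\pi t)^{-n/2}e^{-\vert z\vert^2/4t}$, satisfies
$\pd_t\rho-\De_\Pi\rho=\rho\,\vert z^\perp\vert^2/4t^2\ge 0$, where
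$z^\perp$ is the component of $z$ normal to $\Pi$. So for $\ep>0$,
\begin{equation*}
v(z,t)=\log\int_L\rho(z-y,t+\ep)\,e^{\vert y\vert^2/4T}\,\d V(y)
-\frac{\vert z\vert^2+2nt}{4T}
\end{equation*}
is a barrier, and $v(0,T)\ge\min_Lv_0$. As $\ep\ra 0$ we have
$v_0\ra 0$ uniformly on $L$, while
$v(0,T)\ra\log\Vol(L)-\frac n2\log(4\pi T)-\frac n2$.
\end{proof}

It remains to show that the tori in Theorem B survive until time
$\frac12a^2$. They are displaceable, so Theorem A does not apply. We
replace $\ze$ by equivariant minimax values, of the kind introduced by
Ekeland and Hofer \cite{EkHo} and Viterbo \cite{Vit2}, and first
applied to Lagrangian tori in~\cite{Vit1}.

\subsection{Equivariant minimax values}
\label{s52}

Consider a compact smooth family of autonomous Hamiltonians $F\ge 0$
supported in $\{\vert z\vert<R\}$. Fix $\be(z)=b(\vert z\vert^2)$ with
$\vert\na^2\be\vert\le 1$, where $b=0$ on $[0,R^2]$, $b'>0$ on
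$(R^2,\iy)$, and $b'$ is a constant $\ep_0$ near infinity. Then
$F-\be$ has no 1-periodic orbits in $\{\vert z\vert>R\}$. Its action
functional, on loops $\ga=\sum_j\ga_je^{2\pi ijs}$, is
\begin{equation*}
\cA(\ga)=\pi\sum_jj\vert\ga_j\vert^2+\int_0^1(F-\be)(\ga)\,\d s.
\end{equation*}

We recall the saddle point reduction of Amann--Zehnder \cite{AmZe} and
Conley--Zehnder \cite{CoZe}. Fix $N$ large for the whole family, and
let $E$ be the space of loops with modes $\vert j\vert\le N$. The
functional $\cA$ is uniformly convex in the modes $w^+$ with $j>N$, and
uniformly concave in the modes $w^-$ with $j<-N$. For $\xi\in E$ put
\begin{equation*}
S_F(\xi)=\max_{w^-}\min_{w^+}\cA(\xi+w^-+w^+).
\end{equation*}
This function is smooth in $\xi$ and the parameters, nondecreasing in
$F$, and invariant under the action of $S^1$ rotating loops. On the
fixed subspace of constant loops it equals $F-\be$. It differs from
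$Q(\xi)=\sum_j(\pi j-\ep_0)\vert\xi_j\vert^2$ by a bounded function
with bounded gradient, and $Q$ is nondegenerate of index $d=2n(N+1)$.

The critical points of $S_F$ correspond to the 1-periodic orbits $\ga$,
and the critical values are their actions. In a family $F^t$ we have
$\pd_tS_{F^t}=\int_0^1\pd_tF^t(\ga)\,\d s$ at a critical point. The
nullity is at most $2n$, and the Morse index $\ind\ga$ is within $2n$
of $d-n+\mu$, where $\mu$ is the Conley--Zehnder index of any small
nondegenerate perturbation of the linearized flow. By \eqref{eq4} there
is a constant $C$, depending only on $n$, such that for any Lagrangian
plane carried along $\ga$,
\begin{equation}
\pi(\ind\ga+2n-d)-C\le\Th\le\pi(\ind\ga-d)+C.
\label{eq6}
\end{equation}
We keep this $C$ for the rest of \S\ref{s5}.

Write $E^b=\{S_F\le b\}$, and $E^{-\iy}$ for $E^b$ with $b\ll 0$. With
rational coefficients, $H^*_{S^1}(E,E^{-\iy})=\Q[u]\tau$, where
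$\deg u=2$ and $\tau$ is the Thom class, of degree $d$. For $k\ge 0$
define
\begin{equation*}
c_k(F)=\inf\bigl\{b:u^k\tau\text{ is nonzero in }
H^*_{S^1}(E^b,E^{-\iy})\bigr\}.
\end{equation*}
This is a critical value of $S_F$, so $c_k(0)=0$. It is nondecreasing
in $F$, and 1-Lipschitz in the $C^0$ norm.

\begin{lem} {\rm(a)} If\/ $F\not\equiv 0$ then $c_k(F)>0$.

{\rm(b)} Suppose $\pd_tF^t\ge\De_\Pi F^t$ for $t\in[0,T]$ and all
Lagrangian planes $\Pi\subset\Ker\d F^t$. Then
$c_k(F^T)\ge c_k(F^0)-(2\pi k+C)T$.

{\rm(c)} If\/ $c_k(F)$ is not a critical value of\/ $F,$ it is the
action of a nonconstant orbit along which every Lagrangian plane has
$\Th\ge 2\pi k-C$.
\label{lem52}
\end{lem}

\begin{proof} (a) Choose $z_0$ with $F(z_0)>0$, and let $\ell$ be a
Lipschitz constant for $F$. We have
$\be(z_0+w)\le\frac12\vert w\vert^2$. So if the loop $w$ has only modes
$j>0$, then
\begin{equation*}
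\cA(z_0+w)\ge\Vert w\Vert_{L^2}^2+
\max\bigl(0,F(z_0)-\ell\Vert w\Vert_{L^2}\bigr)\ge\de
\end{equation*}
for some fixed $\de>0$. Hence $S_F\ge\de$ on the invariant affine
subspace $Y=z_0+E^+$, where $E^+\subset E$ is spanned by the positive
modes. The class $\tau$ is the restriction of the Thom class in
$H^d_{S^1}(E,E\setminus Y)$. So it vanishes on $E^b$ for $b<\de$.

(b) Let $\ga$ be an orbit of $F^t$ with $\ind\ga\le d+2k$. Choose a
Lagrangian plane $\Pi_0$ containing $X_{F^t}(\ga(0))$. As $F^t$ is
autonomous, each $\Pi_s$ contains $X_{F^t}$, and so lies in
$\Ker\d F^t$. Lemma \ref{lem21} and \eqref{eq6} give
\begin{equation}
\pd_tS_{F^t}\ge\int_0^1\De_{\Pi_s}F^t\,\d s=-\Th\ge-(2\pi k+C)
\label{eq7}
\end{equation}
at the corresponding critical point.

For large $m$, equivariant cohomology in degree $d+2k$ may be computed
on the vector bundle $E\times_{S^1}S^{2m+1}$ over $\CP^m$. So
$c_k(F^t)$ is the ordinary minimax value of a class of degree $d+2k$,
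for the function $\bar S_t$ induced by $S_{F^t}$ on this bundle.
Corresponding critical points of $\bar S_t$ and $S_{F^t}$ have the same
Morse index. By Sard's and Fubini's Theorems, as in \S\ref{s4}, there
are arbitrarily $C^2$-small functions $G$, supported in a fixed compact
set, with $\bar S_t+G$ Morse for almost all $t$. For such $t$ the
minimax value is attained at a critical point of index $d+2k$. As in
\S\ref{s4}, its derivative is almost everywhere the value of
$\pd_t\bar S_t$ at such a point.

Any limit of these points as $G\ra 0$ is a critical point of some
$\bar S_t$, of index at most $d+2k$. So by \eqref{eq7} and compactness,
the derivative is at least $-(2\pi k+C)-o(1)$, uniformly in $t$.
Integrate and let $G\ra 0$.

(c) Put $c=c_k(F)$. By \eqref{eq6} it is enough to find a critical
point at level $c$ whose index plus nullity is at least $d+2k$. Suppose
there is none. Index plus nullity is upper semicontinuous, so there is
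none at levels in $[b,b']$, for some regular values $b<c<b'$. We may
also suppose that $[b,b']$ contains no critical value of $F$.

Perturbing $S_F$ to a Morse function shows that $H^j(E^{b'},E^b)=0$ for
$j\ge d+2k$. By the Gysin sequence, multiplication by $u$ is then
injective on $H^j_{S^1}(E^{b'},E^b)$ for $j\ge d+2k$. For large $j$,
Borel's localization theorem identifies this group with that of the
pair of fixed sets. The latter vanishes, since $F-\be$ has no critical
value in $[b,b']$. Hence $H^{d+2k}_{S^1}(E^{b'},E^b)=0$. This is
impossible, as $u^k\tau$ is nonzero on $E^{b'}$ and zero on~$E^b$.
\end{proof}

\subsection{Proof of Theorem B}
\label{s53}

Suppose that $L_T=\emptyset$ for some $T<\frac12a^2$. Choose
$T'\in(T,\frac12a^2)$, then an integer $k$, and then $h$, such that
\begin{equation}
(2\pi k+C)T<(2\pi k-C)T'<h.
\label{eq8}
\end{equation}
By Lemma \ref{lem33} there is a barrier with $v_0=0$ near $L$, with
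$v_T\le-1$ everywhere, and with $v_t\le-1$ outside a fixed ball for
$t\le T$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on
$(-\iy,-1]$ and $\chi(0)=1$, and put $F^t=h\chi(v_t)$. Then
\begin{equation*}
\pd_tF^t-\De_\Pi F^t=h\chi'(v)(\pd_tv-\De_\Pi v)
-h\chi''(v)\,\big\vert\d v\vert_\Pi\big\vert^2.
\end{equation*}
If $\Pi\subset\Ker\d F^t$ the last term vanishes, because either
$\d v\vert_\Pi=0$, or $\chi'(v)=0$ and hence $\chi''(v)=0$. So Lemma
\ref{lem52}(b) applies. As $F^T=0$, and $F^0=h$ near $L$, we get
\begin{equation}
c_k(F)\le c_k(F^0)\le(2\pi k+C)T<h
\label{eq9}
\end{equation}
whenever $0\le F\le h$ and $F$ is supported close enough to $L$. Here
$R,N$ are chosen to suit all the Hamiltonians in this proof.

We contradict \eqref{eq9} using action--angle coordinates
$(I,\vartheta)\in\R^n\times\R^n/\Z^n$, with
$\om=\sum\d I_j\wedge\d\vartheta_j$. For small $\de>0$, let
$f:\R^n\ra[0,h]$ be smooth and radial, with $f(0)=h$, with negative
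radial derivative for $0<\vert I\vert<\de$, and with $f=0$ for
$\vert I\vert\ge\de$. Its only critical values are $0$ and~$h$.

Suppose first that $L$ is a monotone torus. By the Lagrangian
Neighbourhood Theorem we can choose coordinates near $L$ with
$L=\{I=0\}$. Let $F=f(I)$. A nonconstant 1-periodic orbit lies on a
torus $\{I={\rm const}\}$ where $m=-\na f(I)\in\Z^n$, and has homology
class $m$. The flow preserves this torus, so its tangent planes have
$\Th=\pi\Mas(m)$. The action is
\begin{equation*}
\tfrac12\pi a^2\Mas(m)+I\cdot m+f(I)\ge\tfrac12a^2\Th,
\end{equation*}
since $I\cdot m=-I\cdot\na f\ge 0$. Now $0<c_k(F)<h$, so Lemma
\ref{lem52}(c) gives $c_k(F)\ge\frac12a^2(2\pi k-C)$. This contradicts
\eqref{eq8} and~\eqref{eq9}.

Suppose next that $L=\Phi(T^n_{a_1,\ldots,a_n})$ for a Hamiltonian
diffeomorphism $\Phi$. Put $I_j=\pi\vert z_j\vert^2\circ\Phi^{-1}$, and
for $\si\in[0,T']$ define
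\begin{equation*}
F_\si=f\bigl(I-A(\si)\bigr),\qquad A_j(\si)=\pi(a_j^2-2\si).
\end{equation*}
For small $\de$ all the $I_j$ are positive on the support. A
nonconstant orbit has class $m=-\na f$ in a fixed finite subset of
$\Z^n$, and the tangent planes of its torus have
$\Th=2\pi\sum_jm_j$. Its action lies in $m\cdot A(\si)+B_m$, where
$B_m$ is the set of critical values of $p\mapsto f(p)+m\cdot p$. This
set has measure zero and does not depend on~$\si$.

The function $c(\si)=c_k(F_\si)$ is positive and Lipschitz. Wherever
$c(\si)<h$, Lemma \ref{lem52}(c) gives $c(\si)-m\cdot A(\si)\in B_m$
for some $m$ with $2\pi\sum_jm_j\ge 2\pi k-C$. A Lipschitz function has
zero derivative almost everywhere on the preimage of a null set.
Therefore $c'(\si)\le-(2\pi k-C)$ almost everywhere on $\{c<h\}$. As
$c(0)<h$ by \eqref{eq9}, the function stays below $h$, and
$c(0)>(2\pi k-C)T'$. This again contradicts \eqref{eq8}
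and~\eqref{eq9}.

So $L_t\ne\emptyset$ for $t<\frac12a^2$, and also for $t=\frac12a^2$ as
$Z(L)$ is compact. Proposition \ref{prop51} now gives \eqref{eq2}.

\section{Two sharp inequalities}
\label{s6}

\subsection{Proof of Theorem C}
\label{s61}

Give $\CP^n$ holomorphic sectional curvature $4$. For $y\in\CP^n$ let
$q=q_y=\cos^2\dist(\,\cdot\,,y)$. Then
$\vert\na q\vert^2=4q(1-q)$. As $q$ generates isometries, its Hessian
is $J$-invariant. So for Lagrangian $\Pi$, the trace $\De_\Pi q$ is half
the full trace, that is, $\De_\Pi q=2-2(n+1)q$. It follows that
\begin{equation}
\De_\Pi q^j\le\al_jq^{j-1}-\be_jq^j,\qquad \al_j=2j(2j-1),\quad
\be_j=2j(2j+n-1).
\label{eq10}
\end{equation}
Equality holds if $\na q\in\Pi$, and for $j=2$ only then. Integrating
over a totally geodesic $\RP^n$ through $y$ shows that the mean of
$q^j$ on it is $m_j=\prod_{i=1}^j\al_i/\be_i$.

Fix $k$, and let $b_0(t),\ldots,b_k(t)$ solve
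\begin{equation*}
b_j'=\al_{j+1}b_{j+1}-\be_jb_j,\qquad b_j(0)=\de_{jk},\qquad b_{k+1}=0.
\end{equation*}
The $b_j$ are nonnegative, and $b_j\ra 0$ as $t\ra\iy$ for $j\ge 1$.
Also $\sum_jm_jb_j$ is constant, so $b_0\ra m_k$. By \eqref{eq10},
\begin{equation*}
v(x,t)=\sum_{j=0}^kb_j(t)\int_Lq_y(x)^j\,\d V(y)
\end{equation*}
is a barrier. If $L$ is heavy, Theorem \ref{thm41} gives
\begin{equation}
\min_{x\in L}\int_Lq_x^k\,\d V\le\ze(v_0)\le\lim_{t\ra\iy}\ze(v_t)
=m_k\Vol(L).
\label{eq11}
\end{equation}
By Laplace's method, $\int_Lq_x^k\,\d V\sim(\pi/k)^{n/2}$ as $k\ra\iy$,
uniformly in $x\in L$. Applied to $\RP^n$, this says that
$m_k\Vol(\RP^n)\sim(\pi/k)^{n/2}$. So \eqref{eq11} yields
$\Vol(L)\ge\Vol(\RP^n)$.

Suppose equality holds. By Theorem A, the classical flow of $L$
consists of heavy Lagrangians for a short time. It cannot decrease
volume, so $L$ is minimal. Fix $y\in L$. Integrating \eqref{eq10} over
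$L$ and using \eqref{eq3}, we see that $m_j^{-1}\int_Lq_y^j\,\d V$ is
nonincreasing in $j$. It starts at $\Vol(L)$ and tends to
$\Vol(\RP^n)$, so it is constant. Equality for $j=2$ shows that
$\na q_y$ is everywhere tangent to $L$. Thus near $y$ the submanifold
$L$ is a union of geodesics through $y$, and agrees with
$\exp_y(T_yL)$, a totally geodesic $\RP^n$. So each component of $L$ is
congruent to $\RP^n$, and the volume allows only one.

\subsection{Proof of Theorem D}
\label{s62}

\begin{lem} Let\/ $G_1,\ldots,G_n$ be independent centred Gaussian
vectors in $\R^n,$ whose covariance matrices $A_j$ have rank at most\/
$2$. Then
\begin{equation*}
\E\,\vert\det(G_1,\ldots,G_n)\vert\le
(2/\pi)^{n/2}\det(A_1+\cdots+A_n)^{1/2}.
\end{equation*}
\label{lem61}
\end{lem}

\begin{proof} We use induction on $n$, the case $n=1$ being an
equality. If $\sum A_j$ is singular then both sides vanish. Otherwise a
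linear change of variables makes $\sum A_j=1$. Condition on $G_n$ and
project the other vectors to $G_n^\perp$. Their covariances add up to
the compression of $1-A_n$ to $G_n^\perp$, which has determinant
$\langle{\rm adj}(1-A_n)G_n,G_n\rangle/\vert G_n\vert^2$. Let
$p,q\in[0,1]$ be the two largest eigenvalues of $A_n$, and let
$g_1,g_2$ be independent standard Gaussians. By induction,
\begin{align*}
\E\,\vert\det(G_1,\ldots,G_n)\vert
&\le(2/\pi)^{(n-1)/2}\,\E\sqrt{p(1-q)g_1^2+q(1-p)g_2^2}\\
&\le(2/\pi)^{n/2}\bigl(\sqrt{p(1-q)}+\sqrt{q(1-p)}\,\bigr).
\end{align*}
The last bracket is at most $1$, by the Cauchy--Schwarz inequality.
\end{proof}

Let $L\subset(S^2)^n$ be Hamiltonian isotopic to the product of
equators, which has volume $(2\pi)^n$. Take independent standard
Gaussian vectors $\xi_1,\ldots,\xi_n\in\R^3$, and put
$f_j(x)=\langle x_j,\xi_j\rangle$. Almost surely, the common zero set
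$T_\xi$ of the $f_j$ is a product of great circles transverse to $L$.
Then $\#(L\cap T_\xi)\ge 2^n$, as the Floer cohomology of the product
of equators has rank $2^n$~\cite{Oh3,ChOh}.

At each $x\in L$ the values $f_j(x)$ are independent standard
Gaussians. They are independent of the gradients $G_j$ of
$f_j\vert_L$. Each $G_j$ is the projection to $T_xL$ of a standard
Gaussian vector in the plane $T_{x_j}S^2$. So the covariances have rank
at most $2$, and add up to the identity of $T_xL$. The Kac--Rice form
of the coarea formula and Lemma \ref{lem61} give
\begin{equation*}
2^n\le\E\,\#(L\cap T_\xi)
=(2\pi)^{-n/2}\int_L\E\,\vert\det(G_1,\ldots,G_n)\vert\,\d V
\le\pi^{-n}\Vol(L).
\end{equation*}
This proves Theorem D.

\section{Conclusions}
\label{s7}

We have not proved Oh's conjecture for the Clifford torus in $\C^n$ or
$\CP^n$. In $\CP^n$ there is a reason why Theorem \ref{thm41} alone
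cannot do so. It holds over every field, and over $\Z_2$ the smaller
Lagrangian $\RP^n$ is heavy. A sharp bound for the torus must use
something which distinguishes the two, such as heaviness in
characteristic zero.

The other limitation is regularity. Level set flows of hypersurfaces
can fatten, and we have not ruled this out for $L_t$ or $L_\iy$. For
hypersurfaces one can still find a Brakke flow inside the level set
flow. This suggests the following.

\begin{quest} Let\/ $L$ be a heavy Lagrangian in a compact
K\"ahler--Einstein manifold. Is there a Brakke flow of Lagrangian
varifolds, starting at\/ $L$ and contained in $L_t,$ whose supports are
heavy? Does $L_\iy$ contain the support of a nonzero stationary
integral Lagrangian varifold?
\end{quest}

A positive answer would attach a minimal Lagrangian variety to every
Hamiltonian isotopy class with nonzero Floer cohomology. Producing such
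varieties is the aim of the variational programme of Schoen and
Wolfson~\cite{ScWo}.

\end{document}
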